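\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Signed graphs and the second local system cohomology of plane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Problem}[Def]{Problem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We prove that the second cohomology of a rank one local system on an
arrangement complement is not determined by the intersection lattice.
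This already fails for ten planes in $\bbP^3$ defined over $\bbQ$.
The proof rests on a formula for this group in terms of a signed graph,
valid for every arrangement containing a tetrahedron. The dimension can
take arbitrarily many values on one lattice, and the failure also occurs
for fiber-type arrangements and for the cohomology of line arrangement
groups.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper concerns the dependence of local system cohomology on the
intersection lattice. We review the problem in \S\ref{subsec:comb} and
\S\ref{subsec:van}, and describe our results in \S\ref{subsec:plan}.

\subsection{Chambers and intersection lattices}
\label{subsec:comb}

Let $\A$ be an arrangement of hyperplanes in $\bbP^\ell=\bbC\bbP^\ell$,
with complement $\M(\A)$ and intersection lattice $L(\A)$. A rank one
local system $\calL$ on $\M(\A)$ is given by its monodromies
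$q_H\in\bbC^*$ ($H\in\A$), subject to $\prod_H q_H=1$. So an isomorphism
of lattices identifies the local systems on the two complements.

The lattice determines the cohomology ring of $\M(\A)$ \cite{os}, but not
its fundamental group \cite{ryb}. The following long-standing problem lies
between these two facts.

\begin{Problem}
\label{prob:main}
Do $L(\A)$ and $(q_H)_{H\in\A}$ determine $\dim H^k(\M(\A),\calL)$?
\end{Problem}

For a real arrangement, the minimality of $\M(\A)$ \cite{dp, ran} leads to
small cochain complexes which compute these groups from the chambers
\cite{yos-lef, ss}. The chambers, however, carry more information than
the lattice.

By Lefschetz's theorem, the case $k=1$ of Problem \ref{prob:main} is a
question on line arrangements. We refer to \cite{ps, xyz} for results on
the local systems coming from Milnor fibers, and to
\cite[Question 7.15]{suc} for a recent formulation. For $\ell=2$, the cases
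$k=1$ and $k=2$ are equivalent, because the Euler characteristic is
combinatorial. The first case beyond line arrangements is therefore
$(k,\ell)=(2,3)$.

\subsection{Vanishing theorems}
\label{subsec:van}

We call $\calL$ \emph{non-resonant} if $H^k(\M(\A),\calL)=0$ for all
$k\neq\ell$. A nonempty intersection $X$ of members of $\A$ is an
\emph{edge}. It is \emph{dense} if $\{H\in\A\mid H\supset X\}$ is
indecomposable. Put $q_X=\prod_{H\supset X}q_H$. We shall use the following
refinement of the criteria in \cite{esv, stv}.

\begin{Thm}
\label{thm:cdo}
(\cite{cdo}) Let $H_\infty\in\A$. If $q_X\neq1$ for every dense edge
$X\subset H_\infty$, then $\calL$ is non-resonant.
\end{Thm}

For indecomposable real line arrangements, Yoshinaga \cite{yos-basis}
showed that this hypothesis holds exactly when $\calL$ is non-resonant and
the bounded chambers form a basis of $H^2$. That stronger property is thus
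combinatorial. Xie \cite{xie} has recently weakened the hypothesis of
Theorem \ref{thm:cdo}, and asks whether non-resonance itself is
combinatorial.

\subsection{Plan of the paper}
\label{subsec:plan}

We answer Problem \ref{prob:main} in the negative for $(k,\ell)=(2,3)$, and
hence whenever $\ell\geq3$ and $2\leq k\leq\ell$. Xie's question has a
negative answer for $\ell=3$ as well. The case of line arrangements is not
settled here. More precisely, we construct the following, all over $\bbQ$.
\begin{itemize}
\item Two lattice-isomorphic arrangements of ten planes in $\bbP^3$ and a
local system with $H^2=\bbC$ on the first, which is non-resonant on the
second (Theorem \ref{thm:main}).
\item For every $r$, one lattice of rank four and one local system for
which $\dim H^2$ takes all the values $0,1,\dots,r$
(Theorem \ref{thm:many}).
\item Two lattice-isomorphic fiber-type arrangements in $\bbP^3$ with
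different $H^2$. Consequently, the second cohomology of a line arrangement
group with rank one coefficients is not combinatorial
(Theorem \ref{thm:fiber} and Corollary \ref{cor:group}).
\item Two non-reduced products of linear forms in four variables, with the
same lattice and multiplicities, whose Milnor fibers have $b_2=37$ and
$b_2=36$ (Corollary \ref{cor:milnor}).
\end{itemize}

In each case the relevant local system is that of $\sqrt{x_0x_1x_2x_3}$.
In \S\ref{sec:diag}, we study the lines on which it is trivial. In
\S\ref{sec:graph}, we compute its second cohomology for an arbitrary
arrangement containing the coordinate planes. In \S\ref{sec:appl}, we
deduce the results above.

Two ideas from the theory of line arrangements lie behind the construction.
The relation among three diagonals in \S\ref{subsec:classes} accounts for the
special character of order two of the non-Fano arrangement, found by Cohen
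and Suciu \cite{cs}. The holonomy of a character along a cycle of lines
with trivial monodromy was studied by Artal \cite{art} and by Artal, Florens
and Guerville-Ball\'e \cite{afg}. Guerville-Ball\'e and Viu-Sos \cite{gv}
used a sign of this kind to distinguish real line arrangements with the
same lattice. We show that in dimension three a similar sign changes a
Betti number.

\section{Tetrahedra and diagonals}
\label{sec:diag}

\subsection{Parameters of planes and diagonals}
\label{subsec:param}

Let $\Delta$ be the arrangement of the four coordinate planes in $\bbP^3$.
It has four \emph{vertices} and six \emph{coordinate lines}, and the latter
form three opposite pairs. Put $T=\M(\Delta)\simeq(\bbC^*)^3$, and write
$X^\circ=X\cap T$ for a linear subspace $X$.

From now on, $\calL$ denotes the local system on $T$ with monodromy $-1$
around each coordinate plane, and also its restriction to any subset of
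$T$. It is self-dual. Homology with coefficients in $\calL$ is the
anti-invariant part of the homology of the unramified double cover
$$
z^2=x_0x_1x_2x_3\qquad(\deg z=2).
$$

\begin{Def}
A plane is \emph{full} if it contains no vertex of $\Delta$. A line is a
\emph{diagonal} if it meets two opposite coordinate lines and contains no
vertex.
\end{Def}

Every full plane has the form
$$
H(a)=\{x_0+a_2a_3x_1+a_3a_1x_2+a_1a_2x_3=0\},\qquad
a=(a_1,a_2,a_3)\in(\bbC^*)^3,
$$
and $H(a)=H(a')$ if and only if $a'=\pm a$. We call $a$ a \emph{parameter}
of the plane. Let $(i,j,k)$ always denote a cyclic permutation of
$(1,2,3)$. The plane $H(a)$ contains exactly three diagonals, namely
$$
D_i(a)=\{x_0+a_ja_kx_i=0,\ \ a_kx_j+a_jx_k=0\},\qquad i=1,2,3.
$$
Every diagonal has this form, and
\begin{equation}
\label{eq:same}
D_i(a)=D_i(a')\iff(a'_j,a'_k)=\pm(a_j,a_k).
\end{equation}

\begin{Lemma}
\label{lem:acyclic}
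\begin{itemize}
\item[(1)] $H^*(T,\calL)=0$.
\item[(2)] If a plane $H\notin\Delta$ is not full, then
$H^*(H^\circ,\calL)=0$.
\item[(3)] Let $X$ be a line meeting $T$. Then $\calL$ is trivial on
$X^\circ$ if and only if $X$ is a diagonal.
\end{itemize}
\end{Lemma}

\begin{proof}
In (2), some variable is absent from the equation of $H$. That variable
splits off a factor $\bbC^*$ of $H^\circ$ on which the monodromy is $-1$,
and the K\"unneth formula gives the vanishing. The same argument proves (1).

In (3), $\calL$ is trivial if and only if every point of $X\setminus T$
lies on an even number of coordinate planes. Since $X$ meets each of the
four planes once, this means that $X\setminus T$ consists of two points
which lie on opposite coordinate lines and are not vertices.
\end{proof}

\subsection{The classes of the diagonals}
\label{subsec:classes}

On $D_i(a)$ we have $x_0x_1x_2x_3=(x_0x_j/a_j)^2$. The difference of the
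two sheets over $D_i(a)^\circ$,
$$
\delta_i(a)=\bigl[\,z=x_0x_j/a_j\,\bigr]-\bigl[\,z=-x_0x_j/a_j\,\bigr],
$$
generates the Borel--Moore homology group
$H_2^{BM}(D_i(a)^\circ,\calL)\simeq\bbC$. Observe that $\delta_i(a)$ does
not depend on $a_i$, and that it changes sign when $(a_j,a_k)$ is replaced
by $(-a_j,-a_k)$.

\begin{Prop}
\label{prop:plane}
Let $H=H(a)$. Then $H^p(H^\circ,\calL)=0$ for $p\neq2$, and
$H_2^{BM}(H^\circ,\calL)\simeq H^2(H^\circ,\calL)$ has dimension one. The
classes $\delta_1(a)$, $\delta_2(a)$, $\delta_3(a)$ have the same image
$\gamma(a)$ in this group, and $\gamma(a)\neq0$. In particular,
$\gamma(-a)=-\gamma(a)$.
\end{Prop}

\begin{proof}
Put $y_0=x_0$, $y_i=a_ja_kx_i$ and $s=a_1a_2a_3z$. Then $H$ is given by
$y_0+y_1+y_2+y_3=0$, and the double cover by $s^2=y_0y_1y_2y_3$. The
positive sheet of $\delta_i(a)$ is $s=y_0y_j$.

The functions $y_0/(y_0+y_i)$ and $y_j/(y_j+y_k)$ give an isomorphism
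$$
U:=H^\circ\setminus D_i(a)\simeq(\bbC\setminus\{0,1\})^2.
$$
It takes $\calL$ to the exterior product of two nontrivial local systems.
Hence $H^0(U,\calL)=H^1(U,\calL)=0$. The Gysin sequence
$$
0\to H^1(H^\circ,\calL)\to H^1(U,\calL)\to H^0(D_i(a)^\circ,\calL)
\to H^2(H^\circ,\calL)
$$
shows that $H^1(H^\circ,\calL)=0$ and that the image of $\delta_i(a)$ is
nonzero. Also $H^0(H^\circ,\calL)=0$. Since $H^\circ$ is an affine surface
of Euler characteristic one, $\dim H^2(H^\circ,\calL)=1$.

On $H$ we have $(y_0+y_i)(y_0+y_j)=y_iy_j-y_0y_k$, and therefore
$$
(s-y_0y_k)(s+y_0y_k)=y_0y_k\,(y_0+y_i)(y_0+y_j).
$$
Over $H^\circ$, the two factors on the left have no common zero. The sheet
$s=y_0y_k$ is the positive one over $D_j(a)$. It is the negative one over
$D_i(a)$, where $y_k=-y_j$. Thus, on the double cover of $H^\circ$,
$$
\operatorname{div}\frac{s-y_0y_k}{s+y_0y_k}=\delta_j(a)-\delta_i(a).
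$$
The Borel--Moore class of a principal divisor is zero, so the images of
$\delta_i(a)$ and $\delta_j(a)$ agree.
\end{proof}

\section{Signed graphs}
\label{sec:graph}

Let $\A=\Delta\sqcup\B$ be any arrangement in $\bbP^3$ containing $\Delta$.
On $\M(\A)\subset T$, the local system $\calL$ has $q_H=-1$ for
$H\in\Delta$ and $q_H=1$ for $H\in\B$.

\subsection{The graph of diagonals}

\begin{Def}
Let $\Gamma(\A)$ be the following bipartite graph. Its nodes are the planes
of $\B$ and the diagonals contained in at least two planes of $\B$. Its
arcs are the pairs of nodes $(X,H)$ with $X\subset H$.

A connected component of $\Gamma(\A)$ is \emph{balanced} if all its planes
are full, and one parameter can be chosen for each of them so that any two
planes through a common diagonal have parameters differing in exactly one
coordinate.
\end{Def}

By (\ref{eq:same}), a parameter for one plane forces the choice for its
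neighbours. Going around a cycle of full planes, we return with the original
parameter or with its negative. So every such cycle has a sign, and a
component of full planes is balanced when all its signs are $+1$. An
isolated full plane is a balanced component.

The graph and the set of full planes are determined by $L(\A)$ and the
subset $\Delta$. We shall see that the signs are not.

\subsection{The cohomology in degree two}

\begin{Prop}
\label{prop:kernel}
We have $H^0(\M(\A),\calL)=H^1(\M(\A),\calL)=0$. The group
$H^2(\M(\A),\calL)$ is isomorphic to the space of families
$c_{X,H}\in H_2^{BM}(X^\circ,\calL)$, indexed by the arcs of $\Gamma(\A)$,
such that
\begin{equation}
\label{eq:system}
\sum_{H}c_{X,H}=0\ \text{ for every }X,\qquad
\sum_{X}\iota_*c_{X,H}=0\ \text{ for every full }H.
\end{equation}
Here $\iota:X^\circ\to H^\circ$ is the inclusion.
\end{Prop}

\begin{proof}
Let $Z=\bigcup_{H\in\B}H^\circ$, so that $\M(\A)=T\setminus Z$. By
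Lemma \ref{lem:acyclic} (1) and Poincar\'e duality, $H_c^*(T,\calL)=0$.
Hence
\begin{equation}
\label{eq:dual}
H^p(\M(\A),\calL)^*\simeq H_c^{6-p}(\M(\A),\calL)\simeq H_c^{5-p}(Z,\calL).
\end{equation}
Define a sheaf $\calQ$ on $Z$ by the exact sequence
$$
0\to\calL_Z\to\bigoplus_{H\in\B}\calL_{H^\circ}\to\calQ\to0.
$$
It is supported on the union of the curves $X^\circ$, where $X$ runs over
the lines which meet $T$ and for which $\B_X=\{H\in\B\mid H\supset X\}$ has
at least two elements. Outside finitely many points, its restriction to
$X^\circ$ is $\calL\otimes(\bbC^{\B_X}/\bbC)$, where $\bbC$ is the subspace
of constant vectors. Removing finitely many points does not change $H_c^p$
for $p\geq2$. Therefore $H_c^p(Z,\calQ)=0$ for $p\geq3$, and
$$
H_c^2(Z,\calQ)=\bigoplus_X H_c^2(X^\circ,\calL)\otimes(\bbC^{\B_X}/\bbC).
$$
By Lemma \ref{lem:acyclic} (2), Proposition \ref{prop:plane} and duality,
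$H_c^p(H^\circ,\calL)=0$ for $p\geq3$ and all $H\in\B$. It follows that
$H_c^p(Z,\calL)=0$ for $p\geq4$, and that $H_c^3(Z,\calL)$ is the cokernel
of the restriction map
$$
\bigoplus_H H_c^2(H^\circ,\calL)\longrightarrow
\bigoplus_X H_c^2(X^\circ,\calL)\otimes(\bbC^{\B_X}/\bbC).
$$
By Lemma \ref{lem:acyclic}, only full planes contribute on the left, and
only diagonals on the right. The dual of the right-hand side is the space
of families satisfying the first condition in (\ref{eq:system}). The
transpose of restriction is $\iota_*$. Now apply (\ref{eq:dual}).
\end{proof}

\begin{Thm}
\label{thm:formula}
Suppose that $\Gamma(\A)$ has $e$ arcs, $d$ diagonals, $f$ full planes and
$\beta$ balanced components. Then
$$
\dim H^2(\M(\A),\calL)=e-d-f+\beta.
$$
\end{Thm}

\begin{proof}
The system (\ref{eq:system}) has $e$ unknowns and $d+f$ equations. We must
show that the space of linear relations among the equations has dimension
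$\beta$. A relation is a family of linear forms $\phi_X$ on
$H_2^{BM}(X^\circ,\calL)$ and $\phi_H$ on $H_2^{BM}(H^\circ,\calL)$ with
\begin{equation}
\label{eq:rel}
\phi_X+\phi_H\circ\iota_*=0\qquad\text{for every arc }(X,H).
\end{equation}
Here $\phi_H=0$ if $H$ is not full. If $H$ is full, then $\iota_*$ is an
isomorphism by Proposition \ref{prop:plane}. So on a component containing
a plane which is not full, the only solution is zero.

Consider a component all of whose planes are full. A solution on it is
determined by its value at one node. By (\ref{eq:rel}), the numbers
$\phi_{H(a)}(\gamma(a))$ agree up to sign. A nonzero solution can therefore
be scaled so that each plane has a unique parameter $a$ with
$\phi_{H(a)}(\gamma(a))=1$. If $D_i(a)=D_i(a')$ for two of these
parameters, then (\ref{eq:rel}) gives $\delta_i(a)=\delta_i(a')$. This
means that $(a_j,a_k)=(a_j',a_k')$, so the component is balanced.

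Conversely, on a balanced component, the chosen parameters define a
nonzero solution by $\phi_{H(a)}(\gamma(a))=1$ and
$\phi_{D_i(a)}(\delta_i(a))=-1$.
\end{proof}

\section{Applications}
\label{sec:appl}

\subsection{Ten planes}
\label{subsec:ten}

For $\ep=\pm1$, let $\A_\ep=\Delta\cup\{H_1,\dots,H_6\}$, where
$H_m=\{h_m=0\}$ is given as follows.
$$
\begin{array}{c|c|l}
m&\text{parameter}&h_m\\ \hline
1&(1,1,1)&x_0+x_1+x_2+x_3\\
2&(2,1,1)&x_0+x_1+2x_2+2x_3\\
3&(2,3,1)&x_0+3x_1+2x_2+6x_3\\
4&(2,3,7)&x_0+21x_1+14x_2+6x_3\\
5&(\ep,3,7)&x_0+21x_1+7\ep x_2+3\ep x_3\\
6&(\ep,\ep,7)&x_0+7\ep x_1+7\ep x_2+x_3
\end{array}
$$
We read $m$ modulo $6$ and put $X_m=H_m\cap H_{m+1}$. By (\ref{eq:same}),
each $X_m$ is a diagonal.

\begin{Lemma}
\label{lem:lattice}
Let $N_\ep$ be the $6\times4$ coefficient matrix of $h_1,\dots,h_6$. For
both values of $\ep$, exactly twelve square minors of $N_\ep$ vanish. They
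have rows $\{m,m+1\}$ and columns $\{0,i\}$ or $\{j,k\}$, where
$i\equiv m\pmod3$. Consequently $L(\A_{1})\simeq L(\A_{-1})$, no three
planes contain a common line, and the dense edges are the ten planes and
twelve quadruple points.
\end{Lemma}

\begin{proof}
No entry is zero. A $2\times2$ minor vanishes exactly when two entries of
the entrywise quotient of its rows are equal. For consecutive rows these
quotients are
\begin{gather*}
(1,1,2,2),\quad(1,3,1,3),\quad(1,7,7,1),\\
(1,1,\tfrac\ep2,\tfrac\ep2),\quad(1,\tfrac\ep3,1,\tfrac\ep3),\quad
(1,\tfrac\ep7,\tfrac\ep7,1).
\end{gather*}
For the pairs $13,14,15,24,25,26,35,36,46$ they are
\begin{gather*}
(1,3,2,6),\quad(1,21,14,6),\quad(1,21,7\ep,3\ep),\\
(1,21,7,3),\quad(1,21,\tfrac{7\ep}2,\tfrac{3\ep}2),\quad
(1,7\ep,\tfrac{7\ep}2,\tfrac12),\\
(1,7,\tfrac{7\ep}2,\tfrac\ep2),\quad
(1,\tfrac{7\ep}3,\tfrac{7\ep}2,\tfrac16),\quad
(1,\tfrac\ep3,\tfrac\ep2,\tfrac16),
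\end{gather*}
and each of these has four distinct entries.

For the larger minors, we must show that any three of $H_1,\dots,H_6$ meet
in a single point, which lies in $T$, and that no four have a common point.
Parametrize $X_m$ as in the table below, so that $X_m^\circ=\{uv\neq0\}$.
Each of the other four forms restricts to a nonzero multiple of $tu+v$,
and the table lists $t$. When two values appear, the first is for $\ep=1$.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|cccccc}
&(x_0,x_1,x_2,x_3)&h_1&h_2&h_3&h_4&h_5&h_6\\ \hline
X_1&(u,-u,v,-v)&&&\frac12&-\frac52&-5\ep&-1\\
X_2&(2u,2v,-u,-v)&1&&&-\frac13&-\frac5{39},\frac15&-\frac5{13},-\frac35\\
X_3&(6u,2v,-3v,-u)&-5&-1&&&\frac17&-\frac{5\ep}7\\
X_4&(21u,-u,3v,-7v)&-5&-\frac52&-\frac12&&&\ep\\
X_5&(7\ep u,v,-u,-7\ep v)&-1&-\frac5{13},-\frac35&-\frac5{39},-\frac15&\frac\ep3&&\\
X_6&(u,v,-v,-u)&&1&-5&-\frac57&-\frac\ep7&
\end{array}
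$$
In each row the four values are nonzero and distinct. This settles every
triple and quadruple containing two consecutive indices.

Only the triples $135$ and $246$ remain. For $\ep=1$, their intersections
are the points $(-15:-7:24:-2)$ and $(-28:-8:11:7)$. For $\ep=-1$, they are
$(-3:1:3:-1)$ and $(14:2:-1:-7)$. All four points lie in $T$.

Finally, the determinants of four defining forms of $\A_\ep$ are, up to
sign, $1$ and the square minors of $N_\ep$. So the two arrangements have the
same twelve dependent quadruples. Any two of these share at most two planes,
which gives the remaining assertions.
\end{proof}

We can now prove the main theorem.

\begin{Thm}
\label{thm:main}
The arrangements $\A_1$ and $\A_{-1}$ have isomorphic intersection
lattices, and every isomorphism between them preserves $\calL$. The
dimensions of $H^p(\M(\A_\ep),\calL)$ for $p=0,1,2,3$ are
$$
(0,0,1,45)\ \text{ if }\ep=1,\qquad(0,0,0,44)\ \text{ if }\ep=-1.
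$$
Thus neither the second characteristic variety (the set of rank one local
systems with $H^2\neq0$) nor non-resonance is determined by the lattice.
\end{Thm}

\begin{proof}
A coordinate plane contains six quadruple points, while each $H_m$ contains
four. So every lattice isomorphism preserves $\Delta$, and hence $\calL$.

If two full planes share a diagonal, then their coefficient matrix has a
vanishing $2\times2$ minor. By Lemma \ref{lem:lattice}, $\Gamma(\A_\ep)$
is therefore the cycle $H_1,X_1,H_2,\dots,H_6,X_6$. It has $e=12$ and
$d=f=6$. The parameter $(1,1,1)$ for $H_1$ forces the listed parameters for
$H_2,\dots,H_6$. The last one, $(\ep,\ep,7)$, differs from $(1,1,1)$ in
exactly one coordinate if and only if $\ep=1$.
Proposition \ref{prop:kernel} and Theorem \ref{thm:formula} now give the
dimensions for $p\leq2$.

By Lemma \ref{lem:lattice} and \cite{os}, the Betti numbers of
$\M(\A_\ep)$ are $1$, $9$, $\binom92=36$ and $\binom93-12=72$. The Euler
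characteristic is $-44$, which gives the dimension for $p=3$.
\end{proof}

\begin{Cor}
Problem \ref{prob:main} has a negative answer for essential arrangements
over $\bbQ$ whenever $\ell\geq3$ and $2\leq k\leq\ell$.
\end{Cor}

\begin{proof}
Regard $\M(\A_\ep)$ as the complement of nine affine planes, and pull
$\calL$ back to the arrangement complement
$\M(\A_\ep)\times(\bbC^*)^{\ell-3}$. The two twisted Poincar\'e polynomials
differ by $t^2(1+t)^{\ell-2}$.
\end{proof}

\begin{Cor}
\label{cor:milnor}
Let $F_\ep=\{x\in\bbC^4\mid x_0x_1x_2x_3(h_1\cdots h_6)^2=1\}$. Then
$b_2(F_1)=37$ and $b_2(F_{-1})=36$.
\end{Cor}

\begin{proof}
The map $F_\ep\to\M(\A_\ep)$ is a cyclic cover of degree $16$. Hence
$$
H^2(F_\ep,\bbC)=\bigoplus_{\zeta^{16}=1}H^2(\M(\A_\ep),\calL_\zeta),
$$
where $\calL_\zeta$ has monodromy $\zeta$ around the coordinate planes and
$\zeta^2$ around the planes $H_m$. At a quadruple point $X$ we have
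$q_X=\zeta^6$. So Theorem \ref{thm:cdo}, with $H_\infty=\{x_0=0\}$, shows
that the summands with $\zeta\neq\pm1$ vanish. The summand with $\zeta=1$
has dimension $36$, and $\calL_{-1}=\calL$.
\end{proof}

\subsection{Many values on one lattice}

\begin{Thm}
\label{thm:many}
For every $r\geq1$, there are arrangements $\A^{(0)},\dots,\A^{(r)}$ of
$6r+4$ planes in $\bbP^3$, defined over $\bbQ$ and containing $\Delta$, such
that
$$
\dim H^2(\M(\A^{(n)}),\calL)=n\qquad(0\leq n\leq r),
$$
and whose lattices are isomorphic by maps fixing the planes of $\Delta$.
\end{Thm}

\begin{proof}
Take signs $\ep_1,\dots,\ep_r$ and points $b^1,\dots,b^r\in(\bbQ^*)^3$. Let
$\B$ consist of $r$ blocks of six planes. The $\nu$-th block consists of the
planes $H(b^\nu a)$, where $a$ runs over the six listed parameters of
$\A_{\ep_\nu}$ and the product is entrywise. Its coefficient matrix is
$N_{\ep_\nu}$ with the columns multiplied by the entries of the coefficient
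vector $\lambda^\nu$ of $H(b^\nu)$.

Regard a square minor of the whole $6r\times4$ matrix as a multihomogeneous
polynomial in $\lambda^1,\dots,\lambda^r$. Its Laplace expansion along the
blocks has one term for each distribution of its columns among the blocks.
Different distributions give different monomials. Each coefficient is, up to
sign, a product of minors of the matrices $N_{\ep_\nu}$. By
Lemma \ref{lem:lattice}, whether this polynomial is zero does not depend on
the signs $\ep_\nu$.

The vectors $\lambda^\nu$ arising from rational $b^\nu$ are Zariski dense in
$\bbP^3$. So we can choose $b^1,\dots,b^r$ such that none of the nonzero
polynomials vanishes, for any choice of signs. The resulting $2^r$
arrangements have the same lattice.

Every $2\times2$ minor with rows in different blocks is nonzero. Hence
planes from different blocks are distinct and share no diagonal. The graph
is a disjoint union of $r$ cycles, and the $\nu$-th cycle is balanced if and
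only if $\ep_\nu=1$. By Theorem \ref{thm:formula}, $\dim H^2$ is the number
of such $\nu$.
\end{proof}

\subsection{Fiber-type arrangements and group cohomology}

We enlarge $\A_\ep$ in two steps. First choose a generic rational point
$O\in\bbP^3$, and let $\pi:\bbP^3\setminus\{O\}\to\bbP^2$ be the projection
from $O$. Let $\calC$ be the arrangement of the lines $\pi(X)$, where $X$
runs over the one-dimensional edges of $\A_\ep$. Next choose a generic
rational point $O'\in\bbP^2$. Form $\calC'$ by adding to $\calC$ the lines
joining $O'$ to the intersection points of $\calC$. Each added line contains
exactly one intersection point of $\calC$.

The planes through $O$ lying over the lines of $\calC'$ are called
\emph{vertical}. Let $\widehat\A_\ep$ consist of $\A_\ep$ and the vertical
planes. The projections from $O$ and $O'$ make $\M(\widehat\A_\ep)$ an
iterated fiber bundle of punctured affine lines. So $\widehat\A_\ep$ is
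fiber-type in the sense of \cite{fr}, and its complement is a $K(\pi,1)$
space.

\begin{Thm}
\label{thm:fiber}
The isomorphism $L(\A_1)\simeq L(\A_{-1})$ extends to an isomorphism
$L(\widehat\A_1)\simeq L(\widehat\A_{-1})$, and
$$
\dim H^2(\M(\widehat\A_1),\calL)=4,\qquad
\dim H^2(\M(\widehat\A_{-1}),\calL)=3.
$$
\end{Thm}

\begin{proof}
We first compare the lattices. If three distinct lines in $\bbP^3$ have no
common point, then their common transversals lie in a quadric or in a union
of two planes. Since $O$ is generic, distinct one-dimensional edges have
distinct images, and three of the images are concurrent if and only if the
three edges are. Thus $L(\A_\ep)$ determines $L(\calC)$, and hence
$L(\calC')$. This gives the rank of every set of vertical planes.

Now let $S$ consist of planes $P_1,\dots,P_n\in\A_\ep$, with $n\geq1$, and a
set $S'$ of vertical planes. Since $O\notin P_1$,
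$$
\operatorname{rank}S=1+\operatorname{rank}
\bigl(S'\cup\{\langle O,P_1\cap P_m\rangle\mid 2\leq m\leq n\}\bigr),
$$
where $\langle\ \rangle$ denotes the linear span. All planes on the right
are vertical. This proves the first assertion.

To find $\Gamma(\widehat\A_\ep)$, let $D$ be a diagonal lying in at least
two planes of $\widehat\A_\ep$.

Suppose that $D$ lies in some $H_m$. There are finitely many such diagonals,
and they do not depend on $O$. We claim that $D$ is one of $X_1,\dots,X_6$.
This is already known if $D$ lies in a second plane of $\A_\ep$. Otherwise
$\pi(D)\in\calC'$. The two points of $D\setminus T$ are edges of $\A_\ep$,
so $\pi(D)$ contains two intersection points of $\calC$. Therefore
$\pi(D)=\pi(X)$ for a one-dimensional edge $X$ of $\A_\ep$. As $O$ is
generic, $D=X$, and the claim follows. The diagonal $X_m$ lies in exactly
three planes, namely $H_m$, $H_{m+1}$ and the full plane
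$V_m=\langle O,X_m\rangle$.

Suppose that $D$ lies in no $H_m$. Then it lies in two vertical planes, so
it is one of the three diagonals through $O$. Each of these lies over the
point where the images of two opposite coordinate lines meet. That point is
a double point of $\calC$, because opposite coordinate lines are disjoint.
Hence $D$ lies in exactly three planes. Two of them contain a coordinate
line and are not full. The third lies over an added line. It is full,
because the vertices of $\Delta$ project to other intersection points of
$\calC$. The nine planes obtained from the three diagonals are distinct
from each other and from the planes $V_m$.

Apart from isolated nodes, the graph therefore consists of three stars and
the cycle $\Gamma(\A_\ep)$ with the six leaves $V_m$ attached. We apply
Proposition \ref{prop:kernel}. The equation at $V_m$ forces
$c_{X_m,V_m}=0$, so the component containing the cycle contributes
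$\dim H^2(\M(\A_\ep),\calL)$. Each star has three unknowns and two
independent equations, so it contributes $1$.
\end{proof}

\begin{Cor}
\label{cor:group}
There are two lattice-isomorphic line arrangements over $\bbQ$, whose
complements have fundamental groups $G_1$ and $G_{-1}$, and characters
$\chi_\ep:G_\ep\to\{\pm1\}$ which agree on corresponding meridians, such that
$$
\dim H^2(G_1,\bbC_{\chi_1})=4,\qquad\dim H^2(G_{-1},\bbC_{\chi_{-1}})=3.
$$
\end{Cor}

\begin{proof}
Cut $\widehat\A_\ep$ by a generic rational plane. The lattice of the
section is a truncation of $L(\widehat\A_\ep)$. By \cite{hl}, the inclusion
of its complement into $\M(\widehat\A_\ep)$ induces an isomorphism of
fundamental groups, which preserves meridians. Let $\chi_\ep$ be the
monodromy of $\calL$. Since $\M(\widehat\A_\ep)$ is a $K(\pi,1)$ space, the
assertion follows from Theorem \ref{thm:fiber}.
\end{proof}

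\section{Remarks and problems}
\label{sec:rem}

Corollary \ref{cor:group} concerns group cohomology. The complement of a
line arrangement need not be a $K(\pi,1)$ space, so the corollary does not
answer Problem \ref{prob:main} for $\ell=2$.

Our construction has no direct analogue in that case. Let $\calL$ be any
nontrivial rank one local system on the complement of a line arrangement
$\A$, and let $U$ be the complement of the lines with $q_H\neq1$. There is an
exact sequence
$$
0\to H^1(U,\calL)\to H^1(\M(\A),\calL)\to
\bigoplus_{q_H=1}H^0(H\cap U,\calL)\to H^2(U,\calL).
$$
Suppose that the lines with $q_H\neq1$ are not concurrent. Then a line which
contributes to the direct sum passes through at least two of their
intersection points. For a given $U$, there are only finitely many such
lines. In contrast, the diagonals of a tetrahedron move in two-parameter
families, and this freedom allowed us to close a cycle with either sign.

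Our local system also has trivial monodromy around every plane outside
$\Delta$. For this reason, the polynomials in Corollary \ref{cor:milnor}
are not reduced. We leave the following question open.

\begin{Problem}
For $\ell=3$, is $\dim H^2(\M(\A),\calL)$ determined by the lattice and the
monodromies when $q_H\neq1$ for all $H\in\A$? In particular, is the second
Betti number of the Milnor fiber of a reduced arrangement combinatorial?
\end{Problem}

\end{document}
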